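\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Rs}{\mathcal{R}}
\newcommand{\Ls}{\mathcal{L}}
\newcommand{\Ms}{\mathcal{M}}
\newcommand{\Ns}{\mathcal{N}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\db}{\bar\partial}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\jj}{\mathrm{j}}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\title{Generic global existence and unbounded waves for the\\ doubly periodic focusing Davey--Stewartson II equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that on every flat torus, generic initial data of arbitrary size give global and recurrent solutions of the focusing Davey--Stewartson II equation. Near a large constant background, with amplitude outside a discrete set, the data which blow up are nevertheless dense, and the generic solution grows faster than any prescribed function along a sequence of times. Both results are derived from the geometry of the theta divisor of real curves without real points.
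\end{abstract}

\tableofcontents

\section{Introduction}

Fay's trisecant identity \cite{Fay} and its degenerations produce explicit solutions of many integrable equations. One of these is the focusing Davey--Stewartson II equation (DS2$^-$),
\begin{equation}\label{DS}
\ii q_t+\tfrac12(\partial^2+\db^2)q+2\phi q=0,\qquad
\partial\db\phi=\tfrac12(\partial^2+\db^2)|q|^2,
\end{equation}
where $\partial=\partial/\partial z$. Its theta-functional solutions were found by Malanyuk \cite{Mal}, and were derived from a degenerate Fay identity by Kalla \cite{Kal}. They have the form
\begin{equation}\label{theta}
q(z,t)=\frac{\Theta(\mathbf e+\int_a^b)}{\Theta(\mathbf e)}\,e^{G}.
\end{equation}
Here $\Theta$ is the theta function of a compact Riemann surface of genus $g$, the points $a,b$ are exchanged by an anti-holomorphic involution, and $\mathbf e\in\C^g$, $G\in\C$ are affine functions of $z,\bar z,t$. The smoothness criterion of \cite{Mal}, recalled in \cite{Kal}, singles out the surfaces for which all these solutions are regular.

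The aim of this paper is to use the solutions (\ref{theta}), including the singular ones, to describe the general solution of (\ref{DS}) on a torus $\T=\C/\Lambda$. The lattice $\Lambda$ is arbitrary, and $\phi$ is normalized to have zero mean. The initial data belong to $H^\sigma(\T)$ with $1<\sigma\le\infty$, where $H^\infty=C^\infty$. A property is called \emph{generic} if it holds on a countable intersection of dense open sets. We make no claim about probability measures on the data.

Equation (\ref{DS}) is focusing and $L^2$-critical. In the plane it has the blow-up solution of Ozawa \cite{Oza}, and the numerical study \cite{KMR} suggested that blow-up is generic. On the other hand, the singularities of the explicit solutions in \cite{Tai21} disappear when a parameter is varied. Global solutions, possibly with singularities, were constructed for a dense set of data in the plane in \cite{LV}. On the torus, local well-posedness is studied in \cite{God,LZ}. Grinevich and Santini \cite{GS} solved the periodic problem to leading order for small perturbations of a constant background. For two unstable modes, Coppini, Grinevich and Santini \cite{CGS} found explicit periodic solutions which blow up. They argued by matched asymptotic expansions that generically the first anomalous wave does not blow up, although it can be arbitrarily high, and they expect such high waves to occur later, during the recurrence.

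Our first main result (Theorem \ref{global}) shows that blow-up on a torus is always unstable, whatever the size of the data:

\smallskip
\emph{For each $T$, the data whose solution exists on $[-T,T]$ form a dense open subset of $H^\sigma(\T)$. The generic solution is global, and returns arbitrarily close to its initial value at arbitrarily large times.}
\smallskip

Our second main result (Theorem \ref{growth}) shows that these global solutions obey no bound at all. Let $A>0$ be large enough and outside a discrete set; the explicit condition is given in Section 5.

\smallskip
\emph{In a neighbourhood of the constant solution $q=A$, the data which blow up in finite time are dense. For any positive continuous function $h$, the generic solution issued from this neighbourhood is global and recurrent, and satisfies}
\[
\limsup_{t\to\pm\infty}\frac{\|q(t)\|_{L^p}}{h(t)}=\infty\qquad\text{\emph{for all} } p>2 .
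\]
The same growth follows for every Sobolev norm of positive order, while the $L^2$ norm is conserved. The closest result of this kind known to us is the generic superpolynomial growth found by G\'erard and Grellier \cite{GG} for the cubic Szeg\H{o} equation. The use of Baire's theorem to produce unbounded orbits comes from \cite{Han,GG}.

The two results have a common explanation. The involution has no fixed points and acts on the relevant line bundles with square $-1$. Consequently every real zero of $\Theta$ is a singular point of the theta divisor, and such points have codimension four. The three variables of (\ref{DS}) are too few to hit this set generically. But when the set is not empty and the frequencies are rationally independent, the solution passes arbitrarily close to it.

To transfer this picture to general data we approximate them by theta-functional data with the same periods. Such approximation theorems go back, in two dimensions, to Krichever \cite{Kri89}, who treated the heat and Schr\"odinger operators. The spectral curve of the Dirac operator was studied in \cite{Tai06,Sch,BPP}, and the related density of conformal tori of finite spectral genus is anticipated in \cite{BLPP}. We close the gaps by the method of adapted Fourier coefficients, as presented in \cite{Pos} for Hill's operator; see \cite{Kla} for Fermi curves of Schr\"odinger operators. Density alone is not sufficient for our purpose. The approximating curves must be nonsingular, their frequencies must be independent, and real zeros of $\Theta$ must be found in a neighbourhood of the background which does not shrink as the genus grows.

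In Section 2 we construct the approximating potentials. Section 3 identifies them with solutions (\ref{theta}) and proves the first main result. The frequencies are studied in Section 4, and the second main result is proved in Section 5. Two auxiliary computations are placed in Appendices A and B.

\section{Spectral curves of the doubly periodic Dirac operator}

In this section we work with a complexified operator, having two independent potentials $q,r$. The pair $(q,r)$ is called \emph{real} if $r=-\bar q$.

\subsection{Floquet solutions}

Let $\Lambda'$ be the lattice of those $n\in\C$ for which $e_n=\exp(nz-\bar n\bar z)$ is $\Lambda$-periodic. We write $q=\sum q_ne_n$ and $r=\sum r_ne_{-n}$, and denote by $\langle f\rangle$ the mean of $f$ over $\T$. Consider the Dirac system and its transpose,
\begin{equation}\label{Dirac}
\db\psi_1=q\psi_2,\quad \partial\psi_2=r\psi_1;\qquad\qquad
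\db\chi_1=-r\chi_2,\quad \partial\chi_2=-q\chi_1 .
\end{equation}
Their Floquet solutions are $\psi=e^{kz+l\bar z}u$ and $\chi=e^{-kz-l\bar z}v$ with periodic $u,v$. Thus $u$ lies in the kernel, and $v$ in the kernel of the transpose, of
\[
L(k,l)=\begin{pmatrix}\db+l&-q\\-r&\partial+k\end{pmatrix}:H^1(\T)^2\to L^2(\T)^2 .
\]
The multipliers of $\psi$ correspond to the class of $(k,l)$ in
\[
X=\C^2/\{(n,-\bar n):n\in\Lambda'\}\simeq(\C^*)^2 .
\]
The map $w=k+\bar l:X\to\C$ is proper. The \emph{spectral curve} $\Gamma\subset X$ is the set where $L$ is not invertible.

The family $L$ is holomorphic and Fredholm of index zero. Hence it is locally equivalent, through invertible holomorphic factors, to $\mathrm{Id}\oplus M$ with a finite square matrix $M$. The function $F=\det M$ is determined up to a non-vanishing factor. A point of $\Gamma$ is called \emph{simple} if $dF\ne0$ there. At a simple point the kernels are one-dimensional, and
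\begin{equation}\label{dF}
dF\ \text{ is a non-zero multiple of }\ \langle\chi_1\psi_1\rangle\,dl+\langle\chi_2\psi_2\rangle\,dk .
\end{equation}
For real potentials, the antilinear map $J(\psi_1,\psi_2)=(\bar\psi_2,-\bar\psi_1)$ preserves both systems (\ref{Dirac}). It satisfies $J^2=-1$ and covers the involution $\tau(k,l)=(\bar l,\bar k)$ of $\Gamma$.

\subsection{Finite-gap potentials}

For $q=r=0$, the curve consists of the lines $l=0$ and $k=0$, which cross at the points $(n,0)\sim(0,\bar n)$. Let $\Pi$ be a closed fundamental parallelogram of $\Lambda'$ centred at $0$, and let $\Omega$, $\Omega'$ be the interiors of $\frac32\Pi$, $\frac74\Pi$. The \emph{$n$-th chart} is $(k,l)=(n+x,y)$ with $x,\bar y\in\Omega'$. Fix $s>3$, and let $B^s$ be the Banach algebra with norm $\sup_m(1+|m|)^s|f_m|$.

\begin{lemma}\label{red}
Put $\varrho=\|(q,r)\|_{B^s}$ and assume that $\varrho^2/(1+|n|)$ is small enough. In the $n$-th chart, $L$ is equivalent to $\mathrm{Id}\oplus M_n$, where
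\[
M_n=\begin{pmatrix}y-\alpha&-\beta\\-\gamma&x-\delta\end{pmatrix},\qquad
|\alpha|+|\delta|\le\frac{C\varrho^2}{1+|n|},\qquad
|\beta-q_n|+|\gamma-r_n|\le\frac{C\varrho^3}{(1+|n|)^{s+1}} .
\]
The entries are holomorphic in $x,y,q,r$, and
\begin{equation}\label{second}
\alpha=\sum_{m\ne n}\frac{q_mr_m}{n-m+x}+O(\varrho^4),\qquad
\delta=\sum_{m\ne n}\frac{q_mr_m}{\bar n-\bar m+y}+O(\varrho^4).
\end{equation}
A vector $\mathbf u\in\ker M_n$ corresponds to $u\in\ker L$ such that $(u_1,e_nu_2)$ has mean $\mathbf u$ and differs from $\mathbf u$ by at most $C\varrho|\mathbf u|/(1+|n|)$ in the uniform norm. The analogous statement holds for the transposes. For real potentials, $M_n(\bar y,\bar x)J=JM_n(x,y)$.
\end{lemma}

The proof is given in Appendix A. Now fix $R>0$, let $\varrho<4R$, and choose $N$ large in terms of $R,s,\Lambda$. For $|n|>N$, the contraction principle gives a unique point $o_n=(x_n,y_n)$ with $x_n,\bar y_n\in\Omega$ at which the diagonal of $M_n$ vanishes. It satisfies $x_n,y_n=O(1/|n|)$.

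Define $\Phi(q,r)$ by replacing the coefficients $(q_n,r_n)$, $|n|>N$, with the values of $(\beta,\gamma)$ at $o_n$. This map is holomorphic, and $\|\Phi(q,r)-(q,r)\|_{B^s}\le C\varrho^3/N$. By Cauchy's estimate and the contraction principle, it has a holomorphic inverse
\[
\Psi(\zeta)=\zeta+O(\|\zeta\|^3),\qquad \|\zeta\|_{B^s}<2R,
\]
with $\Psi\circ\Phi=\mathrm{id}$ for $\varrho<R$. For real potentials, uniqueness gives $y_n=\bar x_n$, and therefore $\gamma=-\bar\beta$ at $o_n$. Thus $\Phi$ and $\Psi$ preserve reality.

Let $S\subset\Lambda'$ be a finite set containing all $n$ with $|n|\le2N$. Let $\mathcal P_S\subset\C^{2|S|}$ be the polydisc of those $\zeta$ of norm less than $2R$ whose coefficients vanish outside $S$. Put
\[
X_S=w^{-1}(S+\Pi),\qquad E=\bigcup_{n\notin S}(n+\Omega).
\]

\begin{proposition}\label{ends}
Let $\zeta\in\mathcal P_S$. The potentials $(q,r)=\Psi(\zeta)$ are smooth. Their curve contains two holomorphic graphs
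\[
l=\lambda(k),\quad k\in E;\qquad\qquad k=\kappa(l),\quad \bar l\in E,
\]
with convergent expansions $\lambda=\sum_{j\ge1}\lambda_jk^{-j}$, $\kappa=\sum_{j\ge1}\kappa_jl^{-j}$ at infinity. The graphs contain every point of $\Gamma$ outside the interior of $X_S$. Their points are simple, except for the crossings $o_n\notin X_S$, $n\notin S$.

Along the first graph there are holomorphic kernel vectors $u,v$ with $\langle u_1\rangle=\langle v_1\rangle=1$ and $\langle v_1u_1\rangle\ne0$. They extend holomorphically to $k=\infty$ with value $(1,0)$. The same holds on the second graph with the two components exchanged.
\end{proposition}

\begin{proof}
Let $n\notin S$, so that $M_n(o_n)=0$. Put $x'=x-x_n$, $y'=y-y_n$. By Cauchy's estimate, $M_n-\mathrm{diag}(y',x')$ has gradient $O(1/|n|)$ for $x,\bar y$ in a fixed neighbourhood of the closure of $\Omega$. Hence
\[
\det M_n=x'y'+O\big((|x'|+|y'|)^2/|n|\big).
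\]
Substitute $y'=\mu x'$ with $\mu$ small. Then $M_n/x'=\mathrm{diag}(\mu,1)+O(1/|n|)$ is holomorphic in $(x',\mu)$. By Rouch\'e's theorem its determinant has exactly one zero $\mu(x')=O(1/|n|)$. There the kernels of this matrix and of its transpose are spanned by holomorphic vectors $(1,O(1/|n|))$. Exchanging $x$ and $y$, we see that the curve in the domain $x,\bar y\in\Omega$ consists of two graphs, which are simple away from $o_n$.

A point $k$ common to two of the sets $n+\Omega$ is at a fixed distance from $\Lambda'$. Only one point of $\Gamma$ with small $l$ lies above it. So the first graphs and their normalized kernel vectors glue together, and likewise the second ones. The behaviour at infinity follows from Lemma \ref{red} and the removable singularity theorem.

Take a point of $\Gamma$ with $w\in n+\Pi$, $n\notin S$. It can be written $(n'+x,y)$ with $x,\bar y\in\Pi$ and $|n'|>N$. Since $\det M_{n'}=xy+O(1/N)$, one of $x,y$ is small. In both cases the point has a representative in the $n$-th chart with coordinates in the above domain. Hence it lies on a graph.

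Finally, $(\partial+k)u_2=ru_1$ shows that $r$ is the coefficient of $1/k$ in $u_2$. If $q,r\in B^{s'}$, then $u(k)\in B^{s'+1}$ by ellipticity, and Cauchy's formula gives $r\in B^{s'+1}$. The second graph gives the same for $q$. By induction $q,r$ are smooth.
\end{proof}

\subsection{Regular potentials}

We call $\zeta\in\mathcal P_S$, and the potentials $\Psi(\zeta)$, \emph{regular} if all points of $\Gamma\cap X_S$ are simple. In that case we separate the two branches at each $o_n$, and add points $a$ and $b$ at $k=\infty$ and $l=\infty$. This gives a compact Riemann surface $\Rs$, with local parameters $1/k$ at $a$ and $1/l$ at $b$.

\begin{proposition}\label{regular}
The regular points form the complement $\mathcal P_S^\circ$ of a proper analytic subset of $\mathcal P_S$. Over $\mathcal P_S^\circ$, the surfaces $\Rs$ form a holomorphic family of connected surfaces of genus $g=|S|-1$.
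\end{proposition}

\begin{proof}
The pairs formed by $\zeta$ and a non-simple point of $\Gamma\cap X_S$ make up an analytic set. It avoids the boundary of the compact set $X_S$, so it is proper over $\mathcal P_S$. Its projection is analytic by Remmert's theorem. Over the complement, the smooth curves near $X_S$ and the two graphs glue into a proper holomorphic submersion.

Now let
\begin{equation}\label{small}
\zeta=\varepsilon\zeta^0,\qquad 0<|\varepsilon|\ll1,\qquad \zeta^0=(q_n^0,r_n^0)_{n\in S}\ \text{ close to }(1,\dots,1).
\end{equation}
Away from the crossings of the two free lines, $\Gamma\cap X_S$ consists of simple points and is a pair of graphs. Near the crossing $n\in S$, Lemma \ref{red} shows that $\det M_n$ has a single critical point. It is non-degenerate, with critical value $-\varepsilon^2q_n^0r_n^0+O(\varepsilon^4)\ne0$. Hence $\zeta$ is regular, and $\Rs$ consists of two spheres joined by $|S|$ annuli. Since $\mathcal P_S^\circ$ is connected, all the surfaces have this topological type.
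\end{proof}

\begin{proposition}\label{dense}
Let $q\in C^\infty(\T)$ and $R>\|q\|_{B^s}$, and let $\mathcal U$ be a neighbourhood of $(q,-\bar q)$ in $B^s$. For every sufficiently large set $S$, there is a non-empty open set of real points of $\mathcal P_S^\circ$ which $\Psi$ maps into $\mathcal U$.
\end{proposition}

\begin{proof}
The coefficients of $\Phi(q,-\bar q)$ are $O(|n|^{-s-1})$, so its Fourier truncations converge in $B^s$. A proper complex analytic subset of $\mathcal P_S$ is nowhere dense among the real points. It remains to use the continuity of $\Psi$.
\end{proof}

\section{Theta-functional solutions and global existence}

From now on a \emph{regular potential} $q$ means a real regular pair $(q,-\bar q)$ for which $|S|$ is odd. Its genus $g$ is then even. Since $s$ is arbitrary in Proposition \ref{dense}, regular potentials are dense in $C^\infty(\T)$. We fix one of them and study its evolution.

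\subsection{The bundle of Floquet solutions}

The solutions $\psi$ form a holomorphic line bundle on $\Rs\setminus\{a,b\}$. We extend it to $a,b$ by the frames of Proposition \ref{ends}, and denote the dual bundle by $\Ls$. In the same way the solutions $\chi$ define $\Ls'$. All expansions at $a,b$ refer to these frames.

For $\bc\in\C^{2g}$ put
\[
E_a=\exp\sum_{j=1}^{2g}c_jk^j,\qquad E_b=\exp\sum_{j=1}^{2g}\bar c_jl^j .
\]
Given a line bundle $\Ms$, let $\Ms_\bc$ be the bundle whose sections are sections $f$ of $\Ms$ outside $a,b$, such that $f/E_a$ is holomorphic at $a$ and $f/E_b$ is holomorphic at $b$. It has the same degree as $\Ms$. We write
\[
[z,t]=(z,\ii t/2,0,\dots,0),\qquad \Ms_z=\Ms_{[z,0]} .
\]
Evaluation of Floquet solutions at $z$ gives a section $\psi_1(z)$ of $\Ls_z(-b)$ and a section $\psi_2(z)$ of $\Ls_z(-a)$.

\begin{lemma}\label{degree}
If $H^0(\Ms_z)\ne0$ for all $z$ in a non-empty open set, then $\deg\Ms\ge g$.
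\end{lemma}

\begin{proof}
On a smaller open set $h^0(\Ms_z)$ is constant, and there is a smooth family of sections $f(z)$ with constant finite order at $a$. The operator $\partial$ preserves the condition at $b$ and lowers the order at $a$ by exactly one. Hence $f,\partial f,\dots,\partial^mf$ are independent sections of $\Ms_z(ma)$. For large $m$, the Riemann--Roch theorem gives $\deg\Ms+m-g+1\ge m+1$.
\end{proof}

\begin{proposition}\label{bundle}
The bundle $\Ns=\Ls(-a-b)$ has degree $g-1$, and $H^0(\Ns_z)=0$ for all $z\in\C$.
\end{proposition}

\begin{proof}
Let $K$ be the canonical bundle. By (\ref{dF}) and Proposition \ref{ends},
\[
\frac{dk}{\langle\chi_1\psi_1\rangle}=-\frac{dl}{\langle\chi_2\psi_2\rangle}
\]
is a section of $K\otimes(\Ls\otimes\Ls')^{-1}$ with double poles at $a,b$ and no other zeros or poles. Thus $\deg\Ls+\deg\Ls'=2g+2$. Lemma \ref{degree}, applied to $\Ls(-b)$ and $\Ls'(-b)$, shows that both degrees are at least $g+1$. So both equal $g+1$.

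For large $m$ the space $H^0(\Ls_z(ma-b))$ has dimension $m+1$. It is therefore spanned by the sections $\partial^j\psi_1(z)$, $0\le j\le m$, which have poles of order exactly $j$ at $a$. No non-zero combination of them vanishes at $a$.
\end{proof}

\subsection{Reality condition and solutions of DS2$^-$}

The involution $\tau$ lifts to $\Rs$ and exchanges $a$ and $b$. It has no fixed points, because a complex line has no antilinear automorphism of square $-1$. The formula $(\hat Jf)(\psi)=\overline{f(J\psi)}$ defines an antilinear map on sections of $\Ls_\bc$ and of $\Ns_\bc$, with $\hat J^2=-1$ and $\hat J\psi_1=\psi_2$.

Let $\mathcal T$ be the identity component of the fixed set of $\Ms\mapsto\overline{\tau^*\Ms}$ in $\mathrm{Pic}^0(\Rs)$. It is a real torus of dimension $g$. Since $H^1(\mathcal O(2ga))=0$, the cocycles $k,\dots,k^{2g}$ at $a$ span $H^1(\mathcal O)$. Hence $\bc\mapsto\mathcal O_\bc$ is a homomorphism of real Lie groups from $\C^{2g}$ \emph{onto} $\mathcal T$. Define
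\[
Z=\{\bc\in\C^{2g}:H^0(\Ns_\bc)\ne0\}.
\]
For $\bc\notin Z$ there is a unique section $\psi_1$ of $\Ns_\bc(a)$ with leading coefficient $1$ at $a$. Put $\psi_2=\hat J\psi_1$. The expansions
\begin{equation}\label{BA}
\begin{aligned}
\psi_1&=E_a(1+\xi/k+\dots),&\psi_2&=E_a(-\bar q/k+\dots)&&\text{at }a,\\
\psi_1&=E_b(q/l+q'/l^2+\dots),\quad&\psi_2&=E_b(1+\bar\xi/l+\dots)\quad&&\text{at }b
\end{aligned}
\end{equation}
define real analytic functions $q(\bc)$, $q'(\bc)$, $\xi(\bc)$ outside $Z$.

These are Baker--Akhiezer functions, and their theta representation is classical \cite{Kri77,Mal,GS}. There is a vector $\mathbf e(\bc)\in\C^g$, affine in $\bc,\bar\bc$, such that $Z=\{\Theta(\mathbf e)=0\}$ and, up to a factor independent of $\bc$,
\[
\psi_1(P)=\frac{\Theta(\mathbf e+\int_a^P)}{\Theta(\mathbf e)}\exp\int^P\Omega_\bc .
\]
Here $\Omega_\bc$ is the normalized differential of the second kind with principal parts $d\ln E_a$, $d\ln E_b$, and its integral is $\ln E_a+o(1)$ at $a$. Near $a$ one has $\int_a^P=-k^{-1}\partial\mathbf e/\partial c_1+\dots$. The expansion at $b$ gives (\ref{theta}), and the expansion at $a$ gives
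\begin{equation}\label{xi}
\xi=-\frac{\partial}{\partial c_1}\ln\Theta(\mathbf e)+\text{an affine function of }\bc,\bar\bc .
\end{equation}

\begin{proposition}\label{solution}
The function $q_\bc(z,t)=q(\bc+[z,t])$ is a $\Lambda$-periodic solution of (\ref{DS}) on any time interval where $\bc+[z,t]\notin Z$ for all $z$. It satisfies $\db\xi=-|q_\bc|^2$. As $\bc\to0$, the functions $q_\bc(\cdot,0)$ are smooth and tend to the given regular potential in $C^\infty(\T)$.
\end{proposition}

\begin{proof}
Let $D=2\ii\partial_t+\partial^2-\db^2$. By (\ref{BA}), the expressions
\[
\db\psi_1-q\psi_2,\qquad D\psi_1-2(\partial\xi)\psi_1+2(\db q)\psi_2
\]
are sections of $\Ns_{\bc+[z,t]}$, so they vanish. The first gives $\db\xi=-|q|^2$ and $q'=q\bar\xi-\db q$. The coefficient of $1/l$ in the second gives $Dq-2\db q'=2q\,\partial\xi-2\bar\xi\,\db q$. Eliminating $q'$ yields (\ref{DS}) with $\phi=-\re\partial\xi$.

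For $z_0\in\Lambda$, multiplication by $\exp(kz_0+l\bar z_0)$ identifies $\Ns_\bc$ with $\Ns_{\bc+[z_0,0]}$ and preserves the leading coefficients at $a,b$. Hence $Z$, $q$ and $\xi-\lambda_1\bar z$ are periodic, and $\langle\phi\rangle=0$. For $\bc=[z,0]$, the sections (\ref{BA}) are the original Floquet solutions, by Proposition \ref{bundle}. This proves the last assertion.
\end{proof}

\subsection{Smoothness of the solutions}

Call a global solution \emph{recurrent} if $q(t_j)\to q(0)$ along some sequence $t_j\to+\infty$, and along some sequence $t_j\to-\infty$.

\begin{theorem}\label{smooth}
For almost every $\bc\in\C^{2g}$, the set $\bc+[\C,\R]$ does not meet $Z$. The solution $q_\bc$ is then global, smooth, and recurrent in $C^\infty(\T)$.
\end{theorem}

\begin{proof}
The map $\hat J$ makes $H^0(\Ns_\bc)$ a quaternionic vector space, so its complex dimension is even. Thus $\bc\in Z$ implies $h^0(\Ns_\bc)\ge2$.

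Suppose that $\Rs$ is not hyperelliptic. By Martens' theorem \cite[Ch.~IV, \S5]{ACGH}, the bundles of degree $g-1$ with $h^0\ge2$ form a variety of complex dimension at most $g-4$. Its intersection with the totally real torus $\Ns\otimes\mathcal T$ has real dimension at most $g-4$. Hence the real analytic set $Z$ has codimension at least four, and $Z+[\C,\R]$ has measure zero.

Suppose that $\Rs$ is hyperelliptic. A non-empty complete linear system of degree $g-1$ is then a multiple of the hyperelliptic pencil plus a base divisor \cite[Ch.~I]{ACGH}. Since $g$ is even, the base divisor has odd degree. For $\Ns_\bc$ it would be invariant under the fixed point free involution $\tau$, which is impossible. So $Z$ is empty.

It remains to prove recurrence. Let $Y$ be the kernel of $\C^{2g}\to\mathcal T$. For $\mathbf y\in Y$, let $f$ be the section of $\mathcal O_{\mathbf y}$ with leading coefficient $1$ at $a$, and let $\eta(\mathbf y)$ be its leading coefficient at $b$. Since $\overline{f\circ\tau}$ is proportional to $f$, we have $|\eta|=1$. Moreover $\eta$ is a character of $Y$, and $q(\bc+\mathbf y)=\eta(\mathbf y)q(\bc)$.

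By compactness of $\mathcal T$ there are $t_j\to\infty$ and $\mathbf y_j\in Y$ with $[0,t_j]-\mathbf y_j\to0$. Passing to a subsequence, and then to differences of distant terms, we may assume that $\eta(\mathbf y_j)\to1$. Then $q_\bc(\cdot,\pm t_j)\to q_\bc(\cdot,0)$.
\end{proof}

The next proposition shows that the points of $Z$ are true singularities.

\begin{proposition}\label{large}
Let $\bc_j\to\bc\in Z$, where no plane $\bc_j+[\C,0]$ meets $Z$. Then $\|q_{\bc_j}(\cdot,0)\|_{L^p}\to\infty$ for every $p>2$.
\end{proposition}

\begin{proof}
Put $\Theta_j(z)=\Theta(\mathbf e(\bc_j+[z,0]))$. By (\ref{xi}) and Proposition \ref{solution}, $\partial\db\ln|\Theta_j|-|q_{\bc_j}|^2$ is a constant independent of $j$. Suppose that the $L^p$ norms are bounded along a subsequence. Since $p/2>1$, on the unit disc $\ln|\Theta_j|$ is the sum of a uniformly bounded logarithmic potential and a harmonic function. These harmonic functions are uniformly bounded above and tend to $-\infty$ at $0$. By Harnack's inequality they tend to $-\infty$ throughout the disc. Hence $H^0(\Ns_{\bc+[z,0]})\ne0$ for $|z|<1$, which contradicts Lemma \ref{degree}.
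\end{proof}

\subsection{Global existence for generic data}

For $\sigma>1$ the space $H^\sigma(\T)$ is an algebra, the multiplier $|q|^2\mapsto\phi$ is bounded on it, and the linear flow of (\ref{DS}) is unitary. Picard iteration therefore gives a unique maximal solution. Its lifespan does not depend on $\sigma$, by the tame product estimate. For $1<\sigma\le\infty$, the data whose solution exists on a given compact interval form an open set, and the solution depends continuously on them.

\begin{theorem}\label{global}
Let $\Lambda$ be any lattice and $1<\sigma\le\infty$. The initial values of global smooth recurrent solutions of the form (\ref{theta}) are dense in $H^\sigma(\T)$. For every $T$, the data whose solution exists on $[-T,T]$ form a dense open set. For generic data in $H^\sigma(\T)$, the solution is global and recurrent in $H^\sigma(\T)$.
\end{theorem}

\begin{proof}
The first assertion follows from Propositions \ref{dense} and \ref{solution} and Theorem \ref{smooth}, and it implies the second. For an integer $T\ge1$, consider the data whose solution exists up to some $t>T$ with $\mathrm{dist}(q(t),q(0))<1/T$. This set is open, and it is dense by the first assertion. Intersect these sets and their analogues for negative times.
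\end{proof}

\section{Frequencies of the theta-functional solutions}

The time evolution is a linear flow on $\mathcal T$. Its velocity $\mathbf W\in H^1(\Rs,\mathcal O)$ is the class of the cocycle equal to $\ii k^2/2$ at $a$ and $-\ii l^2/2$ at $b$. Here we show that this flow is generically dense. As for the KdV equation \cite{KP}, the frequencies are computed at small amplitude and continued analytically. An additional difficulty is that the continuation may change the real cycles.

\begin{theorem}\label{freq}
The regular potentials for which the line $\R\mathbf W$ has dense image in $\mathcal T$ are dense in $C^\infty(\T)$.
\end{theorem}

We first choose the set $S$. Put $\mu(n)=\re(n/\bar n)$ for $n\ne0$, and $\mu(0)=0$.

\begin{lemma}\label{matrix}
Every finite subset of $\Lambda'$ lies in a finite set $S$ of odd cardinality for which the matrix $\mu_S=(\mu(n-m))_{n,m\in S}$ is invertible.
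\end{lemma}

\begin{proof}
Let $0\ne(j_n)\in\ker\mu_S$. The expression $\sum_nj_n\mu(m-n)$ is a rational function of two independent variables $m,\bar m$. It has a pole along $m=n$ whenever $j_n\ne0$. So it is non-zero at some lattice point $m\notin S$. Adjoin this point to $S$. Pairing with $(j_n)$ shows that a null vector of the new matrix has zero $m$-th component. Hence the nullity drops. After finitely many steps $\mu_S$ is invertible.

To adjust the parity, choose $m$ with $\mu_0=\mu(m)\ne0$, and adjoin $\nu m,2\nu m,\dots,d\nu m$ for a large integer $\nu$. As $\nu\to\infty$, the Schur complement of $\mu_S$ tends to $(\mu_0-\mu_0^2\Sigma)\mathbb E-\mu_0\,\mathrm{Id}$. Here $\mathbb E$ is the $d\times d$ matrix of ones and $\Sigma$ is the sum of the entries of $\mu_S^{-1}$. This limit is singular for at most one value of $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{freq}]
Take $S$ as in the lemma. By Proposition \ref{dense}, it suffices to exclude that the flow is non-dense at every point of a real ball in $\mathcal P_S^\circ$. Suppose that this happens.

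\emph{Step 1: analytic continuation.} The lattice of $\mathcal T$ is $2\pi\ii$ times the group of $h\in H^1(\Rs,\Z)$ with $\tau^*h=-h$. This group is isotropic, since $\tau$ reverses orientation. By Kronecker's theorem, at each point of the ball there is an isotropic subspace $C\subset H^1(\Rs,\mathbb Q)$ with a basis $h_1,\dots,h_{g-1}$ such that
\begin{equation}\label{wedge}
\mathbf W\wedge h_1\wedge\dots\wedge h_{g-1}=0\quad\text{in }\textstyle\bigwedge^gH^1(\Rs,\mathcal O).
\end{equation}
These are countably many holomorphic equations in $\zeta$. One of them holds identically on the ball, hence on the whole universal cover of $\mathcal P_S^\circ$.

\emph{Step 2: monodromy.} Transport $C$ to the region (\ref{small}). Let $\mathcal A_n$, $n\in S$, be a small fixed circle around $k=n$ on the sphere containing $a$. The only relation between these cycles is $\sum\mathcal A_n=0$. Their Poincar\'e duals $\mathcal A_n^\vee$ span a Lagrangian subspace $H_0$.

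When $\varepsilon$ turns once around $0$, each critical value in the proof of Proposition \ref{regular} turns twice. By the Picard--Lefschetz formula the monodromy is $1+U$, where
\[
Uh=\pm2\sum_nh(\mathcal A_n)\mathcal A_n^\vee,\qquad U^2=0 .
\]
The intersection number of $Uh$ and $h$ is $\pm2\sum h(\mathcal A_n)^2$. Hence $\ker U=H_0$, and $C\cap UC=0$ because $C$ is isotropic. Therefore
\[
C_\infty=(C\cap H_0)\oplus UC
\]
is a hyperplane in $H_0$.

Relation (\ref{wedge}) holds for all the subspaces $(1+mU)C$, $m\in\Z$. Taking the leading coefficient in $m$ shows that it holds for $C_\infty$. Since $H_0\otimes\C\simeq H^1(\Rs,\mathcal O)$, the vector $\mathbf W$ lies in the span of $C_\infty$. By Serre duality there is a constant vector $(j_n)\ne0$, with $\sum j_n=0$, such that the holomorphic differential $\omega$ with periods $\oint_{\mathcal A_n}\omega=2\pi\ii j_n$ satisfies
\begin{equation}\label{res}
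\operatorname{Res}_ak^2\omega-\operatorname{Res}_bl^2\omega=0
\end{equation}
throughout the region (\ref{small}).

\emph{Step 3: the actions.} Put $I_n=\frac1{2\pi\ii}\oint_{\mathcal A_n}l\,dk$, where $l=\lambda(k)$ is the small determination of $l$. Denote by a dot a variation of $\zeta$. It defines the differential $-\dot F\,dk/F_l=\dot F\,dl/F_k$, which is holomorphic at simple points. On the two graphs it equals $\dot\lambda\,dk$ and $-\dot\kappa\,dl$. So it has at most simple poles, at $a$ and $b$ only, and its periods over $\mathcal A_n$ are $2\pi\ii\dot I_n$. If $\dot I$ is proportional to $(j_n)$, the residues vanish and this differential is a multiple of $\omega$. Then (\ref{res}) reads
\begin{equation}\label{var}
\dot\lambda_3+\dot\kappa_3=0 .
\end{equation}

On $\mathcal A_n$ we have $y=\alpha+\beta\gamma/(x-\delta)=O(\varepsilon^2)$. By Lemma \ref{red}, the $y$-derivatives of $\alpha$ and $\beta\gamma$ are $O(\varepsilon^4)$. Also $\delta=\delta_n+O(\varepsilon^4)$ on this circle, where $\delta_n=\sum_{m\in S,\,m\ne n}q_mr_m/(\bar n-\bar m)$. Hence
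\[
y=\alpha(x,0)+\frac{(\beta\gamma)(x,0)}{x-\delta_n}+O(\varepsilon^6).
\]
Taking residues gives $I_n=\varepsilon^2q_n^0r_n^0+O(\varepsilon^4)$ and
\[
\lambda_3=\sum_n\frac1{2\pi\ii}\oint_{\mathcal A_n}k^2l\,dk=\sum_n(n+\delta_n)^2I_n+O(\varepsilon^6)
=\sum_nn^2I_n+\sum_{n\ne m}\frac{n-m}{\bar n-\bar m}I_nI_m+O(\varepsilon^6).
\]
On the other sphere, Stokes' theorem on the $n$-th annulus gives $\frac1{2\pi\ii}\oint x\,dy=I_n$. So $\kappa_3$ has the same expansion with $n,m$ conjugated, and
\[
\tfrac12(\lambda_3+\kappa_3)=\sum_n\re(n^2)I_n+\sum_{n,m}\mu(n-m)I_nI_m+O(\varepsilon^6).
\]
By Cauchy's estimate these expansions may be differentiated in $\zeta^0$. Choose a bounded variation of $\zeta^0$ with $\dot I_n=\varepsilon^2j_n$. Then (\ref{var}) becomes
\[
\sum_nj_n\re(n^2)+2\varepsilon^2\sum_{n,m}j_n\,\mu(n-m)\,q_m^0r_m^0=O(\varepsilon^4).
\]
Since $\zeta^0$ ranges over an open set, $(j_n)\in\ker\mu_S$. This contradicts the choice of $S$.
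\end{proof}

\section{Perturbations of a constant background}

In this section we prove that $Z$ is non-empty for all regular potentials near a suitable constant, and deduce the second main result.

We call $A>0$ \emph{admissible} if it is not the circumradius of a triangle with vertices in $\Lambda'$, and if there are $n_1,n_2\in\Lambda'$ with $0<|n_i|<2A$, making an angle $\theta$, such that
\begin{equation}\label{triangle}
|\rho_1-\rho_2|<|\sin\theta|<\rho_1+\rho_2,\qquad \rho_i=\sqrt{1-|n_i|^2/4A^2}.
\end{equation}
The circumradii form a discrete set. For any two non-parallel $n_1,n_2$, condition (\ref{triangle}) holds for all large $A$.

\subsection{The Cauchy kernel}

We detect points of $Z$ by means of the Cauchy--Baker--Akhiezer kernel \cite{GO}, which also underlies the Moutard transformations of \cite{Tai21}. Its advantage is that it depends continuously on the potential, regardless of the genus.

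Let $\psi,\chi$ be Floquet solutions of (\ref{Dirac}) at distinct points $P=(k,l)$ and $Q=(k',l')$ of $\Gamma$. The form $\chi_1\psi_1\,dz-\chi_2\psi_2\,d\bar z$ is closed and has non-trivial multipliers. So it has a unique primitive with the same multipliers. Let $\Ss(\psi,\chi)$ be the value of this primitive at $z=0$. It is the sum over $m\in\Lambda'$ of the terms
\begin{equation}\label{kernel}
\frac{\langle v_1u_1e_{-m}\rangle}{k-k'+m}=-\frac{\langle v_2u_2e_{-m}\rangle}{l-l'-\bar m},
\end{equation}
in each of which at least one denominator is non-zero. For $P\ne Q$ it is continuous in $P,Q$ and in $u,v\in H^1$. From the definition, $\Ss(J\psi,J\chi)=-\overline{\Ss(\psi,\chi)}$. Hence the matrix of $\Ss$ with rows $\psi,J\psi$ and columns $\chi,-J\chi$ is a quaternion,
\[
\begin{pmatrix}s&-\bar s'\\ s'&\bar s\end{pmatrix}=s+\jj s',\qquad s=\Ss(\psi,\chi),\quad s'=\Ss(J\psi,\chi).
\]

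\begin{lemma}\label{criterion}
Let $q$ be regular. Let $P_1,P_2,Q_1,Q_2$ and their images under $\tau$ be eight distinct simple points. If the $2\times2$ quaternionic matrix of $\Ss$ with rows $P_1,P_2$ and columns $Q_1,Q_2$ is singular, then $Z\ne\emptyset$.
\end{lemma}

\begin{proof}
For fixed $\chi$ at $Q$, the kernel is a meromorphic section of $\Ls$ in the variable $P$. By (\ref{dF}) and (\ref{kernel}), it has a pole of order exactly one at $Q$, and no other pole in $\Rs\setminus\{a,b\}$. One of the denominators in (\ref{kernel}) has modulus at least $\frac12|w(P)-w(Q)|$, so the section vanishes at $a$ and $b$. It is thus a section of $\Ns(Q)$.

If the matrix is singular, a non-trivial combination of the four columns vanishes at $P_1,\tau P_1,P_2,\tau P_2$. It is a non-zero section of $\Ns(\mathcal D+\tau\mathcal D)$, where $\mathcal D=Q_1+Q_2-P_1-P_2$. The class of $\mathcal D+\tau\mathcal D$ belongs to $\mathcal T$, since $\mathrm{Pic}^0(\Rs)$ is connected.
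\end{proof}

\subsection{Real points of the theta divisor}

\begin{theorem}\label{nonempty}
If $A$ is admissible, there is $\epsilon>0$ such that $Z\ne\emptyset$ for every regular potential, of any genus, with $\|q-A\|_{L^\infty}<\epsilon$.
\end{theorem}

\begin{proof}
The curve of the constant potential is the image in $X$ of $kl=-A^2$. On the circle $k=Ae^{\ii\vartheta}$ we have $l=-\bar k$, and $\tau$ is the shift $\vartheta\mapsto\vartheta+\pi$. Normalize the exponential solutions by
\[
\psi_1(0)=e^{\ii(\vartheta/2+\pi/4)},\qquad \chi_1(0)=2\ii A\,e^{\ii(\vartheta'/2-\pi/4)} .
\]
Since $\psi_2=-(A/k)\psi_1$, we get $J\psi_\vartheta=\psi_{\vartheta+\pi}$. Also $\Ss=\chi_1(0)\psi_1(0)/(k-k')=1/\sin d$, where $d=(\vartheta-\vartheta')/2$. The corresponding quaternion is
\begin{equation}\label{quat}
\frac1{\sin d}+\frac{\jj}{\cos d}=\frac{2e^{\jj d}}{\sin2d}.
\end{equation}

Write $n_i=2\ii A\,e^{\ii\theta_i}\sin\alpha_i$ with $0<\alpha_i<\pi/2$, so that $\rho_i=\cos\alpha_i$ and $\theta=\theta_1-\theta_2$. The angles $\theta_i\pm\alpha_i$ give values of $k$ which differ by $n_i$. They therefore define the same point $O_i\in X$. Since $A$ is not a circumradius, $O_i$ has no further preimage. For the same reason, and because $n_1\ne\pm n_2$, the points $O_1,\tau O_1,O_2,\tau O_2$ are distinct.

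Let $q_\nu$ be regular potentials converging uniformly to $A$. We must show that $Z\ne\emptyset$ for large $\nu$. The double points $O_i$ have $w=0$, so they are resolved on the curves of $q_\nu$. The next lemma, proved in Appendix B, says that this frees one value of the kernel.

\begin{lemma}\label{neck}
Let $\mathcal K\subset\C\setminus\{1/\sin\alpha_i\}$ be compact. For large $\nu$ there are Floquet solutions $\psi,\chi$ for $q_\nu$, at distinct points $P_i,Q_i$, depending continuously on $s\in\mathcal K$, such that uniformly in $s$
\[
P_i,Q_i\to O_i,\qquad \psi\to\psi_{\theta_i+\alpha_i},\quad \chi\to\chi_{\theta_i-\alpha_i}\ \text{ locally in }H^1,\qquad \Ss(\psi,\chi)\to s .
\]
\end{lemma}

Apply the lemma at $O_1,O_2$ with parameters $s_1,s_2$, and put $\alpha=\alpha_1+\alpha_2$. All other values of the kernel converge by continuity. By (\ref{quat}), the matrix of Lemma \ref{criterion} tends to
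\[
\begin{pmatrix}X_1&Y_+\\Y_-&X_2\end{pmatrix},\qquad X_i=s_i+\frac{\jj}{\rho_i},\qquad Y_\pm=\frac{2e^{\jj(\alpha\pm\theta)/2}}{\sin(\alpha\pm\theta)} .
\]
Here $\sin(\alpha\pm\theta)\ne0$, because the four double points are distinct. It suffices to find a non-degenerate zero, with $s_i\ne1/\sin\alpha_i$, of the Schur complement
\[
f:\C^2\to\mathbb H,\qquad f(s_1,s_2)=X_1-Y_+X_2^{-1}Y_- .
\]
Indeed, by Brouwer's degree the Schur complement for $q_\nu$ then also has a zero for large $\nu$.

We look for real $s_i$, and write $X_i=e^{\jj\beta_i}/(\rho_i\sin\beta_i)$ with $\beta_1=(\alpha+\beta)/2$, $\beta_2=(\alpha-\beta)/2$. All entries now commute, and $f=0$ becomes
\[
2\rho_1\rho_2(\cos\beta-\cos\alpha)=\sin^2\alpha-\sin^2\theta .
\]
The right side is non-zero, so any solution has $\sin\beta_1\sin\beta_2\ne0$. By the identity $\sin^2\alpha=\rho_1^2+\rho_2^2-2\rho_1\rho_2\cos\alpha$, the equation is equivalent to
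\[
\sin^2\theta=\rho_1^2+\rho_2^2-2\rho_1\rho_2\cos\beta .
\]
By (\ref{triangle}) it has two solutions $\pm\beta$, with $0<\beta<\pi$. They give different values of $s_1$. An excluded value $s_i=1/\sin\alpha_i$ occurs only for a solution congruent to $\alpha_1-\alpha_2$ modulo $2\pi$, hence for at most one of the two.

Both zeros are non-degenerate. As $s_2$ ranges over $\C$, the quaternion $Y_+X_2^{-1}Y_-$ parametrizes a punctured round sphere in the real span of $1,\jj,e^{\jj\theta}\ii$. Since $\sin\theta\ne0$, the plane described by $X_1$ meets this three-dimensional space transversally, along the line $s_1\in\R$. This line meets the sphere at two distinct points, and so is transversal to it.
\end{proof}

\subsection{Blow-up and unbounded global solutions}

\begin{theorem}\label{growth}
Let $A$ be admissible, let $\epsilon$ be as in Theorem \ref{nonempty}, and let $1<\sigma\le\infty$. Put $\mathcal V=\{q_0\in H^\sigma(\T):\|q_0-A\|_{L^\infty}<\epsilon\}$.
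\begin{enumerate}
\item The data whose solution blows up in finite time form a dense meagre subset of $\mathcal V$.
\item Let $h:\R\to(0,\infty)$ be continuous. For generic $q_0\in\mathcal V$ the solution is global and recurrent, and for every $p>2$
\[
\limsup_{t\to+\infty}\frac{\|q(t)\|_{L^p}}{h(t)}=\limsup_{t\to-\infty}\frac{\|q(t)\|_{L^p}}{h(t)}=\infty .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\mathcal U\subset\mathcal V$ be open and non-empty, and fix $T>0$, $p>2$. By Theorem \ref{freq}, $\mathcal U$ contains a regular potential whose flow is dense in $\mathcal T$. Every half-orbit of this flow is then dense. By Theorem \ref{nonempty}, $Z\ne\emptyset$. Following a point of $Z$ backwards in time, we find an arbitrarily small $\bc$ and a time $t_*>T$ with $\bc+[0,t_*]\in Z$. By Proposition \ref{solution} we may assume that $q_\bc(\cdot,0)\in\mathcal U$.

Choose $\bc_j\to\bc$ as in Theorem \ref{smooth}. The solutions $q_{\bc_j}$ are global, and their initial values converge to $q_\bc(\cdot,0)$. By Proposition \ref{large},
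\begin{equation}\label{infinite}
\|q_{\bc_j}(\cdot,t_*)\|_{L^p}\to\infty .
\end{equation}
By continuous dependence, the solution with initial value $q_\bc(\cdot,0)$ cannot exist on $[0,t_*]$. Together with Theorem \ref{global}, this proves the first assertion.

Let $\mathcal V_{T,p}$ be the set of data in $\mathcal V$ whose solution exists up to some $t>T$ with $\|q(t)\|_{L^p}>Th(t)$. This set is open. By (\ref{infinite}) it meets $\mathcal U$, so it is dense in $\mathcal V$. The same holds for negative times. Intersect these sets over all integers $T\ge1$ and all rational $p>2$, and intersect the result with the generic set of Theorem \ref{global}.
\end{proof}

\appendix

\section{Reduction of the Dirac operator at a resonance}

Here we prove Lemma \ref{red}. In the unknown $\tilde u=(u_1,e_nu_2)$, the operator $L$ becomes
\[
\mathrm{diag}(\db+y,\partial+x)-V,\qquad V=\begin{pmatrix}0&qe_{-n}\\re_n&0\end{pmatrix}.
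\]
Let $G=\mathrm{diag}(G_1,G_2)$ be the inverse of the diagonal part on functions of zero mean, extended by zero on constants. Its symbol is $O((1+|m|)^{-1})$, uniformly in the chart. Put $G_1'=e_nG_1e_{-n}$ and $G_2'=e_{-n}G_2e_n$. Since $(1+|m|)(1+|m\pm n|)\ge1+|n|$,
\begin{equation}\label{G}
\|G_i'\|_{B^s\to B^{s-1}}\le C/(1+|n|),\qquad \|G_i\|_{B^{s-1}\to B^s}\le C .
\end{equation}
We have $(GV)^2=\mathrm{diag}(K_1,K_2)$ with $K_1=G_1qG_2'r$ and $K_2=G_2rG_1'q$. As $s>3$, the space $B^{s-1}$ is also an algebra, and it embeds in $L^\infty$. Hence $\|K_i\|_{B^s\to B^s}\le C\varrho^2/(1+|n|)$, and
\[
(1-GV)^{-1}=(1+GV)\big(1-(GV)^2\big)^{-1}
\]
exists on $B^s$. By elliptic regularity and the Fredholm alternative it also exists on $H^1$.

Eliminating the non-zero Fourier modes gives
\[
\tilde u=(1-GV)^{-1}\mathbf u,\qquad M_n\mathbf u=\mathrm{diag}(y,x)\mathbf u-\langle V\tilde u\rangle .
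\]
With $f_i=(1-K_i)^{-1}1$, the entries of $M_n$ are
\[
\alpha=\langle qG_2'rf_1\rangle,\qquad \beta=\langle qf_2e_{-n}\rangle,\qquad \gamma=\langle rf_1e_n\rangle,\qquad \delta=\langle rG_1'qf_2\rangle .
\]
Since $\|f_i-1\|_{B^s}\le C\varrho^2/(1+|n|)$, the estimates on the entries and (\ref{second}) follow from (\ref{G}). The estimate on $\tilde u$ follows in the same way, because $G_1qe_{-n}=e_{-n}G_1'q$ and $G_2re_n=e_nG_2'r$. The transposed operator is treated identically, and its reduced matrix is the transpose of $M_n$. For real potentials, $J$ commutes with taking the mean and intertwines the operators at $(x,y)$ and $(\bar y,\bar x)$. This gives the last assertion. \qed

\section{The Cauchy kernel near a resolved double point}

Here we prove Lemma \ref{neck}. We drop the index $i$, and work on a small bidisc in the variables $(k,l)$, centred at the representative of $O$ with angle $\theta_i+\alpha_i$.

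\subsection{Normal form}

For the constant potential, $L$ acts on each Fourier mode by a $2\times2$ matrix. Exactly two of these matrices are singular at $O$, and both have rank one. So $L$ is equivalent to $\mathrm{Id}\oplus\mathrm{diag}(y,x)$, where
\[
y=kl+A^2,\qquad x=(k-n)(l+\bar n)+A^2 .
\]
Since $0<|n|<2A$, these functions are local coordinates. For $q_\nu$, the same splitting gives a reduced $2\times2$ matrix converging uniformly to $\mathrm{diag}(y,x)$.

We can make its off-diagonal entries constant by multiplying it on both sides by holomorphic matrices which tend to the identity. This follows from the implicit function theorem in the algebra of absolutely convergent power series. Indeed, the linearized problem asks to write a series as $xf+yf'+\mathrm{const}$, and it has a bounded solution operator. Taking the new diagonal entries as coordinates, we get
\[
L=\mathcal E\,(\mathrm{Id}\oplus M)\,\mathcal E',\qquad M=\begin{pmatrix}y&-\beta\\-\gamma&x\end{pmatrix}.
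\]
The factors $\mathcal E,\mathcal E'$ and the coordinates $x,y$ depend on $\nu$, and converge to those of the constant potential. The constants $\beta,\gamma$ tend to zero. Since the curve $xy=\beta\gamma$ has only simple points, $\beta\gamma\ne0$.

\subsection{Computation of the kernel}

Let $\iota$ and $\pi$ be the inclusion of, and the projection onto, the summand $\C^2$. For $P,Q$ on the curve, the kernel vectors are
\[
u=\mathcal E'(P)^{-1}\iota\,\mathbf u,\qquad v=\mathbf v\,\pi\,\mathcal E(Q)^{-1},\qquad\text{where } M(P)\mathbf u=0,\quad \mathbf vM(Q)=0 .
\]
Write $\Delta$ for the difference of the values at $P$ and $Q$. Then $\mathbf v\,\Delta M\,\mathbf u=0$ and $\Delta M=\mathrm{diag}(\Delta y,\Delta x)$. So for $P\ne Q$ there is a number $\varsigma$ with
\[
\mathbf v_1\mathbf u_1=\varsigma\,\Delta x,\qquad \mathbf v_2\mathbf u_2=-\varsigma\,\Delta y .
\]
We claim that the term $m=0$ of (\ref{kernel}) equals
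\begin{equation}\label{zero}
\mathcal J(P,Q)\,\varsigma+\mathbf v\,\mathcal B(P,Q)\,\mathbf u .
\end{equation}
Here $\mathcal J,\mathcal B$ are holomorphic on the product of two bidiscs and converge as $\nu\to\infty$, and $\mathcal J$ is the Jacobian $\partial(x,y)/\partial(k,l)$ on the diagonal.

To see this, let $\Pi_1,\Pi_2$ be the projections on the two components of $u$, so that $\Delta L=\Pi_1\Delta l+\Pi_2\Delta k$. Put $\mathcal X_j=\pi\mathcal E(Q)^{-1}\Pi_j\,\mathcal E'(P)^{-1}\iota$. For all $P,Q$ in the bidisc,
\[
\mathcal X_1\Delta l+\mathcal X_2\Delta k=\Delta M+\mathcal G\,M(P)-M(Q)\,\mathcal G',
\]
where $\mathcal G=\pi\mathcal E(Q)^{-1}\mathcal E(P)\iota-1$ and $\mathcal G'=\pi\mathcal E'(Q)\mathcal E'(P)^{-1}\iota-1$ vanish on the diagonal. By divided differences, any holomorphic $f$ vanishing on the diagonal can be written $f^k\Delta k+f^l\Delta l$. It follows that
\[
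\mathcal X_1=(\Delta M)^l+\mathcal G^lM(P)-M(Q)(\mathcal G')^l+\mathcal B\,\Delta k
\]
with a holomorphic matrix $\mathcal B$. Apply $\mathbf v$ and $\mathbf u$. The two middle terms disappear, and
\[
\mathbf v(\Delta M)^l\mathbf u=\varsigma\big(\Delta x\,(\Delta y)^l-\Delta y\,(\Delta x)^l\big)=\varsigma\,\mathcal J\,\Delta k,\qquad
\mathcal J=(\Delta x)^k(\Delta y)^l-(\Delta y)^k(\Delta x)^l .
\]
Since $\mathbf v\mathcal X_1\mathbf u=\langle v_1u_1\rangle$, this proves (\ref{zero}) when $\Delta k\ne0$, and by continuity for all $P\ne Q$.

Now let $c$ range over a compact subset of $\C\setminus\{0\}$. Define $P,Q$ on the curve by
\[
x(P)=|\gamma|^{1/2},\qquad x(Q)=c\,\beta\,|\gamma|^{1/2},
\]
and take $\mathbf u=(1,\gamma|\gamma|^{-1/2})$, $\mathbf v=(c|\gamma|^{1/2},1)$. Uniformly in $c$,
\[
P,Q\to O,\qquad \mathbf u\to(1,0),\qquad \mathbf v\to(0,1),\qquad \varsigma=\frac{c}{1-c\beta}\to c .
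\]
After a fixed rescaling, the Floquet solutions converge to $\psi_{\theta_i+\alpha_i}$ and $\chi_{\theta_i-\alpha_i}$. The sum of the terms $m\ne0$ in (\ref{kernel}) converges to a limit independent of $c$. Thus $\Ss(\psi,\chi)\to\mathcal J_0c+s_0$, with constants $\mathcal J_0\ne0$ and $s_0$.

To find $s_0$, apply the same formulas to the constant potential itself, with $P$ on the branch $y=0$ and $Q$ on the branch $x=0$. Then $\varsigma=0$, and (\ref{quat}) gives $s_0=1/\sin\alpha_i$. The choice $c=(s-s_0)/\mathcal J_0$ completes the proof. \qed

\end{document}
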